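\documentclass[reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}
\def\R{{\mathbb R}}
\def\N{{\mathcal N}}
\def\eps{\varepsilon}
\def\loc{{\mathrm{loc}}}
\DeclareMathOperator{\dv}{div}

\title[Ostwald ripening for the Stefan problem]
{Ostwald ripening as a singular limit of the two-phase Stefan problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary: 35R35, 35B27, 80A22; Secondary: 49Q20.}
\keywords{Stefan problem, surface tension, kinetic undercooling,
Ostwald ripening, mean-field limit, weak solutions.}

\begin{document}

\begin{abstract}
We derive the Lifshitz--Slyozov--Wagner equations from the two-phase Stefan
problem with surface tension and kinetic undercooling, without any constraint
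on the shape of the interface. Convergence holds on every finite time interval
and for every weak solution satisfying a local energy inequality. The admissible
data include infinite Poisson clouds of particles, with overlaps. The proof
rests on an inequality which prevents the isoperimetric deficit of an isolated
particle from growing out of zero.
\end{abstract}

\maketitle

\section{Introduction}

We study the limit $\eps\to0$ in the free boundary problem
\begin{equation}\label{stefan}
\left\{\begin{aligned}
\eps^2\partial_tu-\Delta u&=0&&\text{in }\R^3\setminus\Gamma(t),\\
u&=H+\delta V&&\text{on }\Gamma(t),\\
[\![\partial_\nu u]\!]&=V&&\text{on }\Gamma(t),\\
(u(0),E(0))&=(u_0,E_0).
\end{aligned}\right.
\end{equation}
Here $E(t)$ is the solid phase, with indicator function $\chi(t)$, boundary
$\Gamma(t)$ and outer normal $\nu$. The normal velocity is $V$, and $H$ is the
sum of the principal curvatures, so that $H=2/R$ for a ball of radius $R$.
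The undercooling $u$ is continuous across $\Gamma(t)$, and $[\![\cdot]\!]$ is the
outer minus the inner trace. Surface tension, latent heat and conductivity are
normalized to one, $\eps^2$ is the heat capacity, and $\delta>0$ is the
coefficient of kinetic undercooling. For equal conductivities, this is the
nonlinear problem underlying the linear model of \cite{PSS}.

Let $E_0$ consist of particles of size one whose number density is of order
$\eps^2$. Large particles then grow at the expense of small ones, which
disappear. This process is called Ostwald ripening. The theory of Lifshitz,
Slyozov \cite{LS} and Wagner \cite{Wa} postulates that each particle remains a
ball at rest and feels the others only through a mean field $U$. If $y$ is the
space variable in \eqref{stefan}, the mean field depends on $x=\eps y$. For an
initial distribution $\N_0(x,dR_0)$ of radii, the theory leads to
\begin{equation}\label{lsw}
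\left\{\begin{aligned}
(R+\delta)\,\partial_tR&=U(t,x)-2/R\qquad\text{as long as }R>0,\\
\partial_tU-\Delta U&=-\partial_t\int\tfrac{4\pi}3R^3\,\N_0(x,dR_0),\\
R(0)=R_0,\quad U(0)&=U_0.
\end{aligned}\right.
\end{equation}
The radius $R=R(t;x,R_0)$ stays zero once it has vanished, and the second
equation is meant in the sense of distributions. Growth is controlled by
diffusion if $R\gg\delta$ and by the interface if $R\ll\delta$.
We shall prove that \eqref{lsw} is the limit of \eqref{stefan}.

To state the assumptions, put $\psi_0(x)=\exp(-(1+|x|^2)^{1/2})$ and
$U^\eps(t,x)=u^\eps(t,x/\eps)$. A measure $\lambda$ in the variable $y$ is
rescaled by
\[
\int\zeta\,dS_\eps\lambda:=\eps\int\zeta(\eps y)\,d\lambda(y).
\]
Convergence of measures is always vague convergence. For each $\eps$ we are given
data $(u_0^\eps,E_0^\eps)$, a locally finite family of centres $y_i=y_i^\eps$,
and radii $R_i=R_i^\eps\in[0,R_*]$. We assume the following.
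\begin{itemize}
\item[(A1)] $U_0^\eps\to U_0$ in $L_{2,\loc}$, where $U_0\in L_\infty(\R^3)$, and
\[
\eps\sum_i\zeta(\eps y_i,R_i)\to\int\zeta\,d\N_0,
\qquad\zeta\in C_c(\R^3\times[0,R_*]),
\]
where $\N_0=\N_0(x,dR_0)\,dx$ and $\N_0(x,[0,R_*])\le N_*$.
\item[(A2)] For every ball $Q\subset\R^3$,
\[
\lim_{r\to0}\limsup_{\eps\to0}\ \eps\sum_{\eps y_i\in Q}\
\sum_{j\ne i,\ |y_i-y_j|<r/\eps}\frac1{1+|y_i-y_j|}=0.
\]
\item[(A3)] With $B^\eps_0=\bigcup_iB(y_i,R_i)$ we have
\[
S_\eps\big(1_{E_0^\eps\triangle B_0^\eps}\,dy\big)\to0,\qquad
S_\eps|\nabla\chi_0^\eps|\to\Big(\int4\pi R_0^2\,\N_0(x,dR_0)\Big)dx,
\]
and $\int\psi_0(U_0^\eps)^2\,dx+\int\psi_0\,dS_\eps|\nabla\chi_0^\eps|$ is bounded.
\end{itemize}
Since particles may touch, merge and vanish, we work with weak solutions. They
are defined in Section~2, and they exist globally in time by Lemma~\ref{exist}.
Each of them carries a surface measure $\mu_t\ge|\nabla\chi(t)|$, which for a
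classical solution is the area measure of $\Gamma(t)$. Our main result is the
following.

\begin{theorem}\label{main}
Let $T>0$ and $\delta_\eps\to\delta>0$, and assume {\rm(A1)--(A3)}. Then
\eqref{lsw} has exactly one solution on $[0,T]$ with bounded $U$, and $U$ is
continuous for $t>0$. Put
$B^\eps(t)=\bigcup_iB\big(y_i,R(t;\eps y_i,R_i)\big)$. For arbitrary weak
solutions of \eqref{stefan} with coefficient $\delta_\eps$ and data
$(u_0^\eps,E_0^\eps)$, and for every ball $Q$, we have
\begin{gather}
U^\eps\to U\quad\text{in }L_2((0,T)\times Q),\label{conv1}\\
\sup_{0\le t\le T}\eps\,\big|(E^\eps(t)\triangle B^\eps(t))\cap\eps^{-1}Q\big|\to0,
\label{conv2}\\
S_\eps\mu^\eps_t\,dt\to\Big(\int4\pi R(t;x,R_0)^2\,\N_0(x,dR_0)\Big)dx\,dt.
\label{conv3}
\end{gather}
\end{theorem}

The purely diffusion-controlled law is reached when the kinetic undercooling
vanishes as well.

\begin{theorem}\label{ls}
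Let $T>0$ and assume {\rm(A1)--(A3)}. System \eqref{lsw} with $\delta=0$ has
exactly one solution with bounded $U$. There are numbers $\delta_\eps^*\to0$
such that \eqref{conv1}--\eqref{conv3} hold with this solution as the limit
whenever $\delta_\eps^*\le\delta_\eps\to0$.
\end{theorem}

\begin{remark}
(a) Let $(\eps y_i,R_i)$ be a Poisson process with intensity $\N_0/\eps$, and
take $E_0^\eps=B_0^\eps$ and $U_0^\eps=U_0$. The sum in (A2) has mean at most
$CN_*^2|Q|r^2$. Its variance tends to zero, as do the variances of the sums in
(A1) and of $\eps\sum_i\psi_0(\eps y_i)$. Hence every sequence $\eps\to0$ has a
subsequence along which (A1)--(A3) hold almost surely. In this sense
\eqref{conv1}--\eqref{conv3} hold in probability. If the intensity is
homogeneous, infinitely many of the balls overlap.\\[1mm]
(b) If $U_0$ and $\N_0$ do not depend on $x$, then by uniqueness neither does
$U$. The second equation in \eqref{lsw} then says that
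$U+\int\frac{4\pi}3R^3\,\N_0(dR_0)$ is constant. For $\delta=0$ this is the
original model of \cite{LS}.\\[1mm]
(c) The initial interface need not be regular. Condition (A3) only asks that the
particles be round on average, in volume and in area. A vanishing fraction of
them may have arbitrary shapes and positions. Condition (A2) excludes clusters
which would screen their members from the mean field.\\[1mm]
(d) The proof uses $\delta>0$ in an essential way. It does not cover
\eqref{stefan} with $\delta=0$, and it gives no rate of convergence and no
explicit $\delta_\eps^*$.
\end{remark}

The mean-field theory has been derived from models in which the particles are
constrained to be balls. This goes back to Niethammer \cite{Ni}. See \cite{NO}
for the screening regime, \cite{NV} for large and random systems, and \cite{Da}
for interface-controlled growth. The growth law in \eqref{lsw} is studied in
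\cite{DNP}. For the quasi-stationary problem without kinetic undercooling,
Alikakos and Fusco \cite{AF} removed the constraint for classical solutions
made of finitely many separated, almost spherical particles. Continuum limits in
that setting are the subject of \cite{AFK}. Pr\"u{\ss}, Simonett and Zacher
\cite{PSZ} raised the question of coarsening for the Stefan problem with heat
capacity. To our knowledge, Theorem~\ref{main} is the first derivation of the
mean-field theory from the unconstrained parabolic problem, and the first that
admits arbitrary topological changes.

Our approach is based on energy inequalities alone. As in the work of Brakke
\cite{Br} and Soner \cite{So}, they are localized in space, and this lets us
follow one particle at a time. The central step is Lemma~\ref{deficit}. There the
dissipation is split into two halves, as in \cite{SS}, and the interface is
calibrated by a radial field, as in the relative entropy method \cite{FLS,HL}.
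Weak-strong uniqueness for the Mullins--Sekerka flow \cite{FHLS} is a related
result, whose proof uses Allard's regularity theorem. We need no regularity
theory, and rely instead on the isoperimetric inequality of Fusco and Julin
\cite{FJ}.

\section{The mean-field limit}

We first fix the notion of solution. The interface is described by a measure
$\omega$ on $\R^3\times\R^5$, whose points are written $(y;n,b,v)$ with
$n\in\R^3$ and $b,v\in\R$. Its surface measure $\mu$ is given by
\[
\int\zeta\,d\mu=\frac12\int\zeta(y)\,(|n|^2+b^2)\,d\omega .
\]
We write $\int_A\dots d\omega$ for the integral over $y\in A$, $B_K$ for
$B(0,K)$, and $\dot H^1$ for the space of $w\in L_6(\R^3)$ with $\nabla w\in L_2$.

\begin{definition}\label{weak}
A weak solution of \eqref{stefan} on $(0,T)$ consists of
$u\in L_2(0,T;H^1_\loc)$, sets $E(t)$ with $\chi\in C([0,T];L_{1,\loc})$, and a
measurable family $\omega_t$, with the following properties. For
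$w(y)=\psi_0(\eps y)$, the function $\int wu^2\,dy+\int w\,d\mu_t$ is essentially
bounded in $t$, and $\int w|\nabla u|^2\,dy+\int wv^2\,d\omega_t$ is integrable
in $t$. For all $X\in C_c^1(\R^3;\R^3)$, all $\zeta\in C_c^\infty(\R^3)$ and
almost all $t$,
\begin{gather}
\int\chi\dv X\,dy=\int bn\cdot X\,d\omega_t,\qquad
\int\zeta(\chi(t)-\chi_0)\,dy=\int_0^t\!\!\int\zeta bv\,d\omega_\tau\,d\tau,
\label{w1}\\
\int\zeta\big(\eps^2(u(t)-u_0)+\chi(t)-\chi_0\big)\,dy
=-\int_0^t\!\!\int\nabla u\cdot\nabla\zeta\,dy\,d\tau,\label{w2}\\
\int\dv X\,d\mu_t-\int n\cdot DX\,n\,d\omega_t+\delta\int vn\cdot X\,d\omega_t
=\int\chi\dv(uX)\,dy.\label{w3}
\end{gather}
If $\zeta\ge0$, then moreover
\begin{equation}\label{w4}
\begin{split}
&\int\zeta\,d\mu_t+\frac{\eps^2}2\int\zeta u(t)^2
+\int_0^t\Big(\int\zeta|\nabla u|^2+\delta\int\zeta v^2\,d\omega_\tau\Big)d\tau\\
&\quad\le\int\zeta\,d|\nabla\chi_0|+\frac{\eps^2}2\int\zeta u_0^2
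+\int_0^t\Big(\frac12\int u^2\Delta\zeta+\int vn\cdot\nabla\zeta\,d\omega_\tau\Big)d\tau .
\end{split}
\end{equation}
\end{definition}

\begin{remark}\label{moments}
(a) A classical solution with the stated growth is a weak solution. One takes for
$\omega_t$ the area measure of $\Gamma(t)$, lifted by $(n,b,v)=(\nu,1,V)$. In
general, \eqref{w1} gives $|\nabla\chi|\le\mu$, since $2|b||n|\le|n|^2+b^2$.\\[1mm]
(b) Only the second moments of $\omega_t$ in $(n,b,v)$ enter the definition. They
form a positive semidefinite matrix of measures in $(t,y)$. Suppose that such
matrices converge, and that their surface measures are locally bounded uniformly
in $t$. The limit is positive semidefinite, and its surface measure has the form
$\mu=\mu_t\,dt$. All entries except possibly that of $v^2$ are absolutely
continuous with respect to $\mu$. We discard the singular part of this entry and
diagonalize the density of the remaining matrix. This produces a family
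$\omega_t$ with the limiting moments, except that the moment $v^2$ may have
decreased. We call it the limit of the given families.
\end{remark}

\subsection{A single particle}
We begin with an estimate at a fixed time, for an isolated particle exposed to
the undercooling $m$ at infinity.

\begin{lemma}\label{deficit}
Let $\delta>0$, $m\in\R$, $u-m\in\dot H^1$, and $|E|=\frac{4\pi}3R^3$ with
$0<r_0\le R\le1/r_0$. Let $\omega$ have finite second moments. Assume the first
identity in \eqref{w1}, the identity \eqref{w3}, and
\begin{equation}\label{poisson}
-\int\nabla u\cdot\nabla\zeta\,dy=\int\zeta bv\,d\omega,\qquad\zeta\in C_c^\infty(\R^3).
\end{equation}
Put
\[
F=\int bv\,d\omega,\qquad D=\|\nabla u\|_2^2+\delta\int v^2\,d\omega,\qquad
G=\mu(\R^3)-4\pi R^2 .
\]
Then $G\ge0$, and with $C=C(r_0,\delta)$,
\begin{equation}\label{key}
(m-2/R)F\le D+C(1+m^2)G.
\end{equation}
Suppose that $G=0$ and $(m-2/R)F=D$, and let $s=(m-2/R)/(R+\delta)$. Then $E$ is
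a ball $B(y_0,R)$, we have $u=m-Rs\min(1,R/|y-y_0|)$, and $\omega$ has the second
moments of the area measure of $\partial E$ lifted by $(\nu,1,s)$.
\end{lemma}

\begin{proof}
(i) We replace $y,u,m,v,\delta$ by $y/R,Ru,Rm,R^2v,\delta/R$ and normalize
$\omega$ accordingly. Thus we may assume $R=1$. Put $a=m-2=(1+\delta)s$.
Let $P(E)$ be the perimeter. Then $\mu(\R^3)\ge P(E)\ge4\pi$, so $G\ge0$.

Write $r=|y|$ and $e=y/r$. The theorem of \cite{FJ} states that every set $E$
with $|E|=|B_1|$ has a translate for which
\[
\int_{\partial^*E}|\nu-e|^2\,dS\le C\,(P(E)-4\pi).
\]
We work with this translate. The left side equals $2P(E)-2\int_E2/r$. Since
$\int bn\cdot e\,d\omega=\int_E2/r$ and $\int_{B_1}2/r=4\pi$, it follows that
\begin{equation}\label{excess}
\int|n-be|^2\,d\omega+\int_{E\triangle B_1}\Big|\frac1r-1\Big|\,dy\le CG.
\end{equation}
As $|E|=|B_1|$, we obtain
\begin{equation}\label{bulk}
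\int_E f=\int_{B_1}f+O(G)\quad\text{whenever}\quad
|f(r)-f(1)|\le C\Big|\frac1r-1\Big|.
\end{equation}
Let $f$ be smooth and bounded, with bounded derivative. We have
$\frac12(|n|^2+b^2)=bn\cdot e+\frac12|n-be|^2$. Therefore
\begin{equation}\label{surf}
\int f(r)\,d\mu=\int_E\Big(f'+\frac{2f}r\Big)+O(G)=4\pi f(1)+O(G).
\end{equation}
In particular $\mu(B_{1/2})\le CG$. Here and below, test fields without compact
support are admitted by cutting off, since $|E|$ and the moments of $\omega$ are
finite.

\smallskip
(ii) We test the Gibbs--Thomson law. Let $g$ be smooth and nondecreasing, linear
near $0$ with $g(0)=0$, and equal to $1$ for $r\ge\frac12$. Put $X=g(r)e$. For
$r\ge\frac12$ we have $\dv X=2/r$ and $0\le n\cdot DX\,n\le2|n-be|^2$. Hence
\eqref{excess}--\eqref{surf} give
\[
\int\dv X\,d\mu-\int n\cdot DX\,n\,d\omega=8\pi+O(G),\qquad
\int_E\dv X=4\pi+O(G).
\]
Next we write $X\cdot\nabla\chi$ as a divergence. With $k=r^2g$ and $p\in S^2$, set
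\[
A(rp)=\int_0^rk'(\tau)\chi(\tau p)\,d\tau,\qquad Y=r^{-2}(k\chi-A)\,e .
\]
Then $\dv Y=X\cdot\nabla\chi$. On almost every ray $A$ is bounded, and
$\int r^{-2}A^2\,dr=2\int r^{-1}Ak'\chi\,dr$. Since $A\le k$ and $(k/r)'\ge0$,
\[
\|Y\|_2^2=\int_{S^2}\int_0^\infty\chi\Big(\frac{k^2}{r^2}+2A\Big(\frac kr\Big)'\Big)dr\,dp
\le\int_E\big(g^2+2g\,(rg)'\big)\,dy .
\]
For $E=B_1$ there is equality, and the value is $4\pi$. The last integrand is
bounded and equals $3$ for $r\ge\frac12$. Thus $\|Y\|_2^2\le4\pi+CG$ by
\eqref{bulk}.

By density of $C_c^\infty$ in $\dot H^1$ we have
$\int\chi\dv((u-m)X)=\int Y\cdot\nabla u$. So \eqref{w3} becomes
\[
4\pi a=\delta\int vn\cdot X\,d\omega-\int Y\cdot\nabla u+O((1+|m|)G).
\]
We multiply by $s$ and apply Young's inequality, which yields
\begin{equation}\label{half1}
4\pi as\le\frac D2+\frac{s^2}2\Big(4\pi+\delta\int|n|^2\,d\omega\Big)+C(1+m^2)G.
\end{equation}

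\smallskip
(iii) We claim that there is a Lipschitz function $\rho:S^2\to[\frac12,2]$ such
that $z(rp)=\min(1,\rho(p)/r)$ satisfies
\begin{equation}\label{z}
\|\nabla z\|_2^2\le4\pi+CG,\qquad\int(1-z)b^2\,d\omega\le CG.
\end{equation}
If $G=0$, or if $G$ exceeds a small constant, we take $\rho=1$. Otherwise let
$\Sigma=\{\frac12<r<2\}$ and
\[
h(p)=\frac12+\int_{1/2}^2\chi(rp)\,dr .
\]
Then $\int_{S^2}h=4\pi+O(G)$ by \eqref{bulk}. Let $\mathfrak e$ be the radial
projection onto $S^2$ of $|n-be|^2\omega$, restricted to $\frac14<r<3$. Its mass
is at most $CG$.

Choose a cutoff $\eta(r)\ge0$ which equals $1$ on $[\frac12,2]$ and is supported
in $(\frac14,3)$. For $\varphi\ge0$ on $S^2$, \eqref{w1} gives
\[
\int\varphi\,\eta\,r^{-2}\,bn\cdot e\,d\omega
=\iint\varphi\,\eta'\chi\,dr\,dp\le C\int_{S^2}\varphi .
\]
Moreover,
\begin{equation}\label{bb}
b^2\le2bn\cdot e+|n-be|^2 .
\end{equation}
Hence the projection of $b^2\omega|_\Sigma$ is at most $C(dp+\mathfrak e)$.
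Testing \eqref{w1} with fields tangent to the spheres shows that $h\in BV(S^2)$,
and that $|Dh|$ is at most twice the projection of $|b||n-be|\,\omega|_\Sigma$.
By the Cauchy--Schwarz inequality,
\[
|Dh|(\mathcal B)\le C\big(\mathfrak e(\mathcal B)\,|\mathcal B|\big)^{1/2}
+C\mathfrak e(\mathcal B)\qquad\text{for Borel sets }\mathcal B\subset S^2 .
\]
Let $\mathcal A$ be the set where the maximal function of $\mathfrak e$ is at
most $1$. Then $|S^2\setminus\mathcal A|\le CG$. On $\mathcal A$ the maximal
function of $|Dh|$ is bounded. Hence $h$ is $C$-Lipschitz on $\mathcal A$, up to
a null set; see \cite[Section~5.3]{AFP}. Also
$|\nabla h|^2\le C\,d\mathfrak e/dp$ almost everywhere on $\mathcal A$.
Let $\rho$ be a $C$-Lipschitz extension of $h|_{\mathcal A}$ with values in
$[\frac12,2]$. Then $\int|\nabla\rho|^2\le CG$ and $\int\rho=4\pi+O(G)$, so that
\[
\|\nabla z\|_2^2=\int_{S^2}\Big(\rho+\frac{|\nabla\rho|^2}\rho\Big)dp\le4\pi+CG.
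\]

By \eqref{bb} and \eqref{w1} with $X=(1-z)e$, the second estimate in \eqref{z}
will follow from $|E\cap\{r>\rho\}|\le CG$. The part of this set with $r\ge2$ is
controlled by \eqref{excess}, and the part over $S^2\setminus\mathcal A$ has
volume at most $CG$. If $r\mapsto\chi(rp)$ is nonincreasing on $(\frac12,2)$,
then it vanishes on $(h(p),2)$. On every other ray it has an upward jump. By
slicing \cite[Section~3.11]{AFP}, the measure of these rays is at most
\[
4\int_\Sigma d(e\cdot\nabla\chi)_+\le4\int(bn\cdot e)_-\,d\omega
\le2\int|n-be|^2\,d\omega\le CG.
\]
This proves \eqref{z}.

\smallskip
(iv) The function $z$ is bounded, Lipschitz and in $\dot H^1$, so it is
admissible in \eqref{poisson}. Consequently,
\begin{equation}\label{half2}
\begin{split}
aF&=-s\int\nabla u\cdot\nabla z+s\int(\delta+1-z)bv\,d\omega\\
&\le\frac D2+\frac{s^2}2\Big(\|\nabla z\|_2^2
+\frac1\delta\int(\delta+1-z)^2b^2\,d\omega\Big)\\
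&\le\frac D2+\frac{s^2}2\Big(4\pi+\delta\int b^2\,d\omega\Big)+C(1+m^2)G .
\end{split}
\end{equation}
We add \eqref{half1} and \eqref{half2}. Since
$\frac12\int(|n|^2+b^2)\,d\omega=4\pi+G$ and $as=(1+\delta)s^2$, the terms
$4\pi as$ cancel, and \eqref{key} follows.

Finally let $G=0$. Then $E=B_1$ and $n=be$ by \eqref{excess}, and $\mu$ is the
area measure of $S^2$. If $aF=D$, there is equality in Young's inequality in
\eqref{half2}. This means $\nabla u=-s\nabla z$ and $v=sb$.
\end{proof}

We now let $\eps\to0$ near one particle. Fix a radial function
$\kappa\in C_c^\infty(B_2)$ with $0\le\kappa\le1$ and $\kappa=1$ on $B_1$. Put
\[
\kappa_K=\kappa(\cdot/K),\qquad
m^K(t)=\int\kappa_Ku(t)\Big/\int\kappa_K .
\]
The Poincar\'e--Sobolev inequality gives, for $K\le\Lambda$,
\begin{equation}\label{poincare}
\|u-m^K\|_{L_6(B_{2K})}\le C\|\nabla u\|_{L_2(B_{2K})},\quad
|m^K-m^\Lambda|\le CK^{-1/2}\|\nabla u\|_{L_2(B_{2\Lambda})}.
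\end{equation}
For $\delta>0$ and $m\in L_2(0,T)$, the problem
\begin{equation}\label{ode}
(R+\delta)\dot R=m-2/R,\qquad R(0)=R_0\ge0,
\end{equation}
has a unique absolutely continuous solution, which we continue by zero after its
first zero. It satisfies
\begin{equation}\label{odefacts}
R^2\le R_0^2+2\int_0^T|m|,\qquad
\frac d{dt}4\pi R^2+4\pi R^2(R+\delta)\dot R^2=m\,4\pi R^2\dot R.
\end{equation}

\begin{proposition}\label{single}
Let $\eps_k\to0$, $\delta_k\to\delta>0$ and $\Lambda_k\to\infty$. Consider a
corresponding sequence of weak solutions, and suppress the index $k$. Assume that
\begin{itemize}
\item[(a)] $\int_0^T\big(\mu_t(B_{2\Lambda})+\int_{B_{2\Lambda}}|\nabla u|^2
+\int_{B_{2\Lambda}}v^2\,d\omega_t\big)dt$ is bounded;
\item[(b)] $m^\Lambda\to m$ in $L_2(0,T)$;
\item[(c)] $\int_{B_{2\Lambda}}\big(|\chi_0-1_{B_{R_0}}|+\eps^2u_0^2\big)\to0$ and
$|\nabla\chi_0|(B_{2\Lambda})\to4\pi R_0^2$.
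\end{itemize}
Let $R$ solve \eqref{ode}. Then $\chi\to1_{B_{R(t)}}$ in $C([0,T];L_{1,\loc})$.
Furthermore, for $\lambda\in\R$ and $0\le\varphi\in C([0,T])$,
\begin{gather}
\liminf\int_0^T\!\varphi\int_{B_\Lambda}\big(|n|^2+(b+\lambda v)^2\big)d\omega_t\,dt
\ge\int_0^T\!\varphi\,4\pi R^2\big(1+(1+\lambda\dot R)^2\big)dt,\label{low1}\\
\liminf\int_0^T\!\varphi\int_{B_\Lambda}|\nabla u|^2\,dy\,dt
\ge\int_0^T\!\varphi\,4\pi R^3\dot R^2\,dt.\label{low2}
\end{gather}
\end{proposition}

\begin{proof}
(i) Let $K\le\Lambda$ and $F^K=\int\kappa_Kbv\,d\omega_t$. By \eqref{w1} and
\eqref{w2},
\[
\eps^2\Big(\int\kappa_K\Big)\frac d{dt}m^K+F^K=-\int\nabla u\cdot\nabla\kappa_K .
\]
We multiply by $m^K$, integrate, and subtract the result from \eqref{w4} with
$\zeta=\kappa_K$. Since $\int\kappa_Ku^2\ge(m^K)^2\int\kappa_K$, we obtain
\begin{equation}\label{cell}
\begin{split}
&\int\kappa_K\,d\mu_t+\int_0^t\Big(\int\kappa_K|\nabla u|^2
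+\delta_k\int\kappa_Kv^2\,d\omega_\tau\Big)d\tau\\
&\qquad\le4\pi R_0^2+o(1)+\int_0^tm^KF^K\,d\tau+I_K,
\end{split}
\end{equation}
where
\[
I_K=\int_0^T\Big(\int|u-m^K||\nabla u||\nabla\kappa_K|
+\int|v||n||\nabla\kappa_K|\,d\omega_\tau\Big)d\tau .
\]
By (a) and \eqref{poincare},
\begin{equation}\label{IK}
I_K\le C\|\nabla u\|_{L_2((0,T)\times(B_{2K}\setminus B_K))}+C/K.
\end{equation}
We also have
\begin{equation}\label{young}
|m^KF^K|\le\delta_k\int\kappa_Kv^2\,d\omega_t
+\frac{(m^K)^2}{2\delta_k}\int\kappa_K\,d\mu_t .
\end{equation}
Take $K=\Lambda$. Then (b) and Gronwall's lemma show that $\mu_t(B_\Lambda)$ is
bounded uniformly in $t$ and $k$.

\smallskip
(ii) It follows that $\chi$ is bounded in $L_\infty(0,T;BV_\loc)$. By \eqref{w1}
and (a), it is also bounded in $C^{1/2}([0,T];L_{1,\loc})$. We pass to a
subsequence along which
\begin{itemize}
\item $\chi$ converges in $C([0,T];L_{1,\loc})$;
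\item $u$ converges weakly in $L_2(0,T;H^1_\loc)$;
\item $\omega_t$ converges in the sense of Remark~\ref{moments}(b);
\item $|\nabla u|^2\,dy\,dt$ converges on $[0,T]\times\R^3$ to a measure, which is
finite by (a).
\end{itemize}
From now on $u,\chi,\omega_t$ denote the limits. By \eqref{poincare},
$u-m\in L_2(0,T;\dot H^1)$. The identities \eqref{w1}--\eqref{w3} persist with
$\eps=0$, so \eqref{poisson} holds for almost all $t$. The mass $\mu_t(\R^3)$ is
bounded and $\int v^2\,d\omega_t$ is integrable. Thus $|E(t)|$ is finite and
absolutely continuous, with derivative $F=\int bv\,d\omega_t$.

For fixed $K$, the functions $F^K$ converge weakly in $L_2(0,T)$, with a bound
independent of $K$. By \eqref{poincare}, replacing $m^K$ by $m^\Lambda$ in
\eqref{cell} costs at most $CK^{-1/2}$. By \eqref{IK} and the last item above,
$\limsup_kI_K\to0$ as $K\to\infty$. We let $k\to\infty$ and then $K\to\infty$ in
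\eqref{cell}. In the notation of Lemma~\ref{deficit}, this gives
\begin{equation}\label{limitcell}
\mu_t(\R^3)+\int_0^tD\,d\tau\le4\pi R_0^2+\int_0^tmF\,d\tau
\qquad\text{for almost all }t.
\end{equation}

\smallskip
(iii) Define $R(t)$ for the moment by $|E(t)|=\frac{4\pi}3R(t)^3$, and let $t_*$
be its first zero, or $T$ if there is none. On $[0,t_*)$ we have
$\frac d{dt}4\pi R^2=2F/R$. On compact subintervals, \eqref{limitcell} and
\eqref{key} yield
\[
0\le G(t)\le\int_0^t\big((m-2/R)F-D\big)d\tau\le C\int_0^t(1+m^2)G\,d\tau .
\]
Hence $G=0$ almost everywhere. The integrand in the middle is then nonpositive,
so it vanishes. By the second part of Lemma~\ref{deficit}, $E(t)$ is a ball and
$\partial_t\chi$ is $s(t)$ times the area measure of its boundary. Testing this
identity with $1$ and with $y$ shows that $\dot R=s$ and that the centre stays at
the origin. Thus $R$ solves \eqref{ode} on $[0,t_*)$.

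If $t_*<T$, then $\int_0^{t_*}(D-mF)=4\pi R_0^2$ by \eqref{odefacts}. For $t>t_*$,
\eqref{limitcell} and the analogue of \eqref{young} give
\[
\mu_t(\R^3)\le\frac1{2\delta}\int_{t_*}^tm^2\mu_\tau(\R^3)\,d\tau .
\]
So $\mu_t=0$ and $E(t)$ is empty after $t_*$.

The limit of $\chi$ is therefore independent of the subsequence. For $t<t_*$,
Lemma~\ref{deficit} identifies the second moments of $\omega_t$ and gives
$\|\nabla u\|_2^2=4\pi R^3\dot R^2$. Now \eqref{low1} and \eqref{low2} follow by
lower semicontinuity.
\end{proof}

\subsection{Many particles}
From now on the assumptions of Theorem~\ref{main} are in force. We often drop the
index $\eps$ on the microscopic quantities. Let $\psi\ge0$ be smooth with
$|\nabla\psi|+|D^2\psi|\le C\psi\le C'\psi_0$. By cutting off, we may take
$\zeta(y)=\eps\psi(\eps y)$ in \eqref{w4}. Put
\[
\mu^\eps=S_\eps\mu_t\,dt,\qquad f^\eps=S_\eps(bv\,\omega_t)\,dt,\qquad
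d^\eps=S_\eps(v^2\omega_t)\,dt,
\]
where $bv\,\omega_t$ and $v^2\omega_t$ are regarded as measures in $y$. We find
\begin{equation}\label{macro}
\begin{split}
&\frac12\int\psi U^\eps(t)^2+\int\psi\,dS_\eps\mu_t
+\int_0^t\!\!\int\psi\,\big(|\nabla U^\eps|^2\,dx\,d\tau+\delta_\eps\,dd^\eps\big)\\
&\quad\le\frac12\int\psi(U_0^\eps)^2+\int\psi\,dS_\eps|\nabla\chi_0|
+\frac12\int_0^t\!\!\int(U^\eps)^2\Delta\psi
+C\eps\int_0^t\!\!\int\psi\,d(\mu^\eps+d^\eps).
\end{split}
\end{equation}
For $\psi=\psi_0$, Gronwall's lemma and (A3) bound the left side uniformly in $t$
and in small $\eps$. Equation \eqref{w2} reads
\[
\partial_tU^\eps-\Delta U^\eps=-f^\eps .
\]
By the Cauchy--Schwarz inequality, the local mass of $f^\eps$ is bounded in
$L_2(0,T)$. The Aubin--Lions lemma provides a subsequence along which
$U^\eps\to U$ in $L_2(0,T;L_{2,\loc})$, and along which every spatial
mollification of $U^\eps$ converges locally uniformly. We may also assume that
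\[
\mu^\eps\to\bar\mu,\qquad f^\eps\to\bar f,\qquad d^\eps\to\bar d,\qquad
|\nabla U^\eps|^2\,dx\,dt\to\bar g\qquad\text{on }[0,T]\times\R^3 .
\]
Then $\bar\mu=\bar\mu_t\,dt$, and $\partial_tU-\Delta U=-\bar f$ with $U(0)=U_0$.
Until uniqueness is invoked at the end, we work along this subsequence.

Let $Q$ be a ball and $\Lambda$ be fixed. By (A2), the number of indices $i$ such
that $\eps y_i\in Q$ and another centre lies within distance $5\Lambda$ of $y_i$
is $o(1/\eps)$. By a diagonal argument this remains true, for all $Q$, with some
$\Lambda=\Lambda_\eps\to\infty$ satisfying $\Lambda_\eps\le\eps^{-1/2}$. We fix
such a choice. An index is called \emph{isolated} if there is no other centre
within distance $5\Lambda$ of $y_i$. We denote by $m_i^K$ the average $m^K$ of
$u(y_i+\cdot)$, and put $m_i=m_i^\Lambda$. The next lemma shows that most
particles see the mean field.

\begin{lemma}\label{field}
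For every ball $Q$ and every bounded Lipschitz function $\Phi$ on
$\R^3\times[0,R_*]\times L_2(0,T)$,
\[
\eps\sum_{\eps y_i\in Q}\Phi(\eps y_i,R_i,m_i)\to
\int_{Q\times[0,R_*]}\Phi\big(x,R_0,U(\cdot,x)\big)\,d\N_0 .
\]
\end{lemma}

\begin{proof}
Fix $0<r<1$ and let $L=r/\eps$, which exceeds $\Lambda$ for small $\eps$. We have
$m_i-m_i^L=\int uk_i$, where $k_i$ is the difference of two probability densities
that are radial about $y_i$. By Newton's theorem, the potential
$p_i=(-\Delta)^{-1}k_i$ vanishes outside $B(y_i,2L)$. For the same reason,
\[
\Big|\int\nabla p_i\cdot\nabla p_j\Big|\le\frac C{\Lambda+|y_i-y_j|},
\]
and the integral is zero if $|y_i-y_j|\ge4L$.

Let $\|s_i\|_{L_2(0,T)}\le1$, and sum over $\eps y_i\in Q$. Then
\begin{align*}
\eps\sum_i\int_0^Ts_i\,(m_i-m_i^L)\,dt
&=\eps\int_0^T\!\!\int\nabla u\cdot\sum_is_i\nabla p_i\,dy\,dt\\
&\le C\Big(\eps\sum_{i,j}\Big|\int\nabla p_i\cdot\nabla p_j\Big|\Big)^{1/2},
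\end{align*}
since $\nabla U^\eps$ is locally bounded in $L_2$. The diagonal terms contribute
$O(1/\Lambda)$, and the others are controlled by (A2). Taking the supremum over
the $s_i$, we get
\[
\lim_{r\to0}\limsup_{\eps\to0}\ \eps\sum_{\eps y_i\in Q}\|m_i-m_i^L\|_{L_2(0,T)}=0.
\]
Now $m_i^L$ is the value at $\eps y_i$ of the mollification of $U^\eps$ at scale
$r$. This mollification converges locally uniformly to the mollification $U_r$
of $U$. By (A1),
\[
\eps\sum_{\eps y_i\in Q}\Phi(\eps y_i,R_i,m_i^L)\to
\int_{Q\times[0,R_*]}\Phi\big(x,R_0,U_r(\cdot,x)\big)\,d\N_0 .
\]
Finally, $U_r\to U$ in $L_2((0,T)\times Q)$ as $r\to0$, and the $x$-marginal of
$\N_0$ has a bounded density.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
(i) We first apply Proposition~\ref{single} to a typical particle. Fix a ball $Q$
of positive $\N_0$-mass. For an isolated index $i$, let $a_i$ be the quantity in
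condition (a), centred at $y_i$. Put
\[
c_i=\int_{B(y_i,2\Lambda)}\big(|\chi_0-1_{B(y_i,R_i)}|+\eps^2u_0^2\big)
+\Big||\nabla\chi_0|\big(B(y_i,2\Lambda)\big)-4\pi R_i^2\Big|.
\]
All sums in this step run over isolated indices with $\eps y_i\in Q$. The balls
$B(y_i,2\Lambda)$ are disjoint, so $\eps\sum a_i\le C$ by \eqref{macro}.

We claim that $\eps\sum c_i\to0$. For the volume term this is (A3). In the
variable $x$, the union of the balls has measure at most
$C\eps^2\Lambda^3\le C\eps^{1/2}$. The term with $u_0$ thus tends to zero by (A1).
The perimeter is lower semicontinuous and the volume errors are small on average.
Hence the negative parts of the differences
$|\nabla\chi_0|(B(y_i,2\Lambda))-4\pi R_i^2$ have sum $o(1/\eps)$. By (A1) and
(A3), the sum of the differences themselves is at most $o(1/\eps)$. The claim
follows.

Choose one of these indices uniformly at random. By Lemma~\ref{field} and the
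preceding bounds, the laws of $(\eps y_i,R_i,m_i,a_i,c_i)$ are tight. Skorokhod's
representation theorem allows us to assume, along a further subsequence, that
this vector converges almost surely. Its limit has the form
$(x,R_0,U(\cdot,x),a,0)$, where $a<\infty$ and $(x,R_0)$ is distributed according
to the normalized restriction of $\N_0$ to $Q$. Since $\eps y_i$ determines $i$,
we obtain a random sequence of particles. It satisfies the hypotheses of
Proposition~\ref{single} almost surely, with $m=U(\cdot,x)$.

\smallskip
(ii) Let $R(t;x,R_0)$ solve \eqref{ode} with $m=U(\cdot,x)$. We introduce the
densities
\[
\big(\mu^s,f^s,d^s,g^s\big)(t,x)
=\int4\pi R^2\,\big(1,\dot R,\dot R^2,R\dot R^2\big)\,\N_0(x,dR_0),
\]
which describe the spherical particles, and the remainders
\[
\mu^r=\bar\mu-\mu^s,\qquad f^r=\bar f-f^s,\qquad d^r=\bar d-d^s .
\]
Take a nonnegative test function of $(t,x)$. Its oscillation in $x$ on the
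rescaled balls $\eps B(y_i,\Lambda)$ tends to zero. We apply \eqref{low1} to the
random sequence from (i) and use Fatou's lemma. This gives
\[
2\mu^r+2\lambda f^r+\lambda^2d^r\ge0\qquad\text{for all }\lambda\in\R .
\]
Consequently $\mu^r\ge0$, $d^r\ge0$, and
\begin{equation}\label{rest}
|f^r|\le\lambda^{-1}\mu^r+\tfrac12\lambda\,d^r\qquad\text{for all }\lambda>0.
\end{equation}
The rescaled balls have vanishing total measure in bounded sets. The restriction
of $\nabla U^\eps$ to their complement therefore still converges weakly to
$\nabla U$. Using \eqref{low2} inside the balls, we obtain
\begin{equation}\label{g}
\bar g\ge|\nabla U|^2+g^s .
\end{equation}

\smallskip
(iii) We next show that the remainders vanish. Take $\psi=\psi_0(\cdot-x_0)^2$ in
\eqref{macro}. Since $\psi/\psi_0\to0$ at infinity, we can pass to the limit on
the right side. For almost all $t$,
\begin{equation}\label{macrolimit}
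\begin{split}
&\frac12\int\psi U(t)^2+\int\psi\,d\bar\mu_t
+\int_0^t\!\!\int\psi\,d(\bar g+\delta\bar d)\\
&\qquad\le\frac12\int\psi U_0^2+\int\psi\mu^s(0)+\frac12\int_0^t\!\!\int U^2\Delta\psi .
\end{split}
\end{equation}
The initial terms are bounded independently of $x_0$. By Gronwall's lemma and
Sobolev's inequality, $U$ is bounded in $L_2(0,T;L_6(B(x_0,1)))$ uniformly in
$x_0$. From \eqref{ode} and \eqref{odefacts} we get
\[
|f^s|\le C(1+|U|)\big(1+\|U(\cdot,x)\|_{L_2(0,T)}^{1/2}\big).
\]
By the inequalities of Minkowski and H\"older, $f^s$ is bounded in
$L_2(0,T;L_4(B(x_0,1)))$, again uniformly in $x_0$. Let $\Theta$ be the solution of
\[
\partial_t\Theta-\Delta\Theta=-f^s,\qquad\Theta(0)=U_0,
\]
given by Duhamel's formula. For $t\le T$, the heat semigroup maps uniformly local
$L_4$ to $L_\infty$ with norm at most $Ct^{-3/8}$, which is square integrable in
$t$. Hence $\Theta$ is bounded, and continuous for $t>0$. It satisfies
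\begin{equation}\label{theta}
\frac12\int\psi\Theta(t)^2+\int_0^t\!\!\int\psi|\nabla\Theta|^2
=\frac12\int\psi U_0^2+\int_0^t\!\!\int\Big(\frac12\Theta^2\Delta\psi-\psi\Theta f^s\Big).
\end{equation}

We integrate the identity in \eqref{odefacts} against $\psi\,d\N_0\,dt$ and
subtract it from \eqref{macrolimit}. In view of \eqref{g}, this gives
\begin{equation}\label{U}
\begin{split}
&\frac12\int\psi U(t)^2+\int\psi\,d\mu_t^r+\int_0^t\!\!\int\psi|\nabla U|^2
+\delta\int_0^t\!\!\int\psi\,dd^r\\
&\qquad\le\frac12\int\psi U_0^2+\int_0^t\!\!\int\Big(\frac12U^2\Delta\psi-\psi Uf^s\Big).
\end{split}
\end{equation}
The equations for $U$ and $\Theta$ yield
\begin{equation}\label{cross}
\begin{split}
&\int\psi U(t)\Theta(t)+2\int_0^t\!\!\int\psi\nabla U\cdot\nabla\Theta\\
&\quad=\int\psi U_0^2+\int_0^t\!\!\int\big(U\Theta\Delta\psi-\psi(U+\Theta)f^s\big)
-\int_0^t\!\!\int\psi\Theta\,df^r .
\end{split}
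\end{equation}
To justify this, we mollify both equations in $x$. The passage to the limit in
the last term is possible because $\Theta$ is bounded and continuous for $t>0$,
and $f^r$ does not charge $\{t=0\}$.

Add \eqref{theta} and \eqref{U}, and subtract \eqref{cross}. With
$\tilde U=U-\Theta$ we arrive at
\[
\frac12\int\psi\tilde U(t)^2+\int\psi\,d\mu^r_t+\delta\int_0^t\!\!\int\psi\,dd^r
\le\frac12\int_0^t\!\!\int\tilde U^2\Delta\psi+\int_0^t\!\!\int\psi\Theta\,df^r .
\]
We use \eqref{rest} with $\lambda$ so small that
$\lambda\|\Theta\|_\infty\le2\delta$. Gronwall's lemma then shows that
$\tilde U=0$ and $\mu^r=0$, and so $f^r=0$ as well. Thus $U=\Theta$ is bounded,
$(U,R)$ solves \eqref{lsw}, and \eqref{conv1} and \eqref{conv3} hold along the
subsequence.

\smallskip
(iv) It remains to prove \eqref{conv2}. Let $0\le\zeta\in C_c(\R^3)$ and put
\[
J(t)=\int\zeta(x)\,\tfrac{4\pi}3R(t;x,R_0)^3\,d\N_0 .
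\]
Take any times $t_\eps\to t$. By (A1)--(A3),
$\eps\int_{E_0}\zeta(\eps y)\,dy\to J(0)$. The measures $f^\eps$ converge to
$f^s$ and their local mass is bounded in $L_2(0,T)$. Hence \eqref{w1} gives
\[
\eps\int_{E^\eps(t_\eps)}\zeta(\eps y)\,dy\to J(t).
\]
The map $x\mapsto U(\cdot,x)$ is continuous into $L_1(0,T)$. By
Lemma~\ref{stab}(i), $R$ is therefore continuous in $(t,x,R_0)$, and (A1) implies
\[
\limsup\ \eps\int_{B^\eps(t_\eps)}\zeta(\eps y)\,dy\le J(t).
\]
Finally, Proposition~\ref{single} and Fatou's lemma, applied to the random
sequence from (i), give
\[
\liminf\ \eps\int_{E^\eps(t_\eps)\cap B^\eps(t_\eps)}\zeta(\eps y)\,dy\ge J(t).
\]
These three relations imply \eqref{conv2}.

Weak solutions exist by Lemma~\ref{exist}, so we have constructed a solution of
\eqref{lsw} with bounded $U$. It is unique by Lemma~\ref{stab}(ii). Hence the
convergence holds without passing to subsequences.
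\end{proof}

\begin{proof}[Proof of Theorem~\ref{ls}]
For $0<\delta\le1$, let $(U_\delta,R_\delta)$ be the solution of \eqref{lsw}. By
Lemma~\ref{stab}(ii), the functions $U_\delta$ are uniformly bounded, and
$R_\delta^3$ and $\int_0^tU_\delta$ are Lipschitz functions of $\delta$ in the
supremum norm. The right sides of the heat equations are uniformly bounded by
\eqref{linear}. So $U_\delta$ depends continuously on $\delta$ in
$L_2(0,T;L_{2,\loc})$, and it has a limit $U$ as $\delta\to0$. By
Lemma~\ref{stab}(i), $R_\delta$ converges uniformly to the solution of \eqref{ode}
with $\delta=0$ and $m=U(\cdot,x)$. This gives a solution of \eqref{lsw} for
$\delta=0$, which is unique by Lemma~\ref{stab}(ii).

We metrize the convergences \eqref{conv1}--\eqref{conv3} by countably many balls
and test functions. Let $\operatorname{err}(\eps,\delta)$ be the supremum, over
all weak solutions with coefficient $\delta$, of the resulting distance from
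$(U_\delta,R_\delta)$. Theorem~\ref{main} allows $\delta_\eps$ to vary, and the
limit depends continuously on $\delta$. Hence, for every $k$,
\[
\sup_{1/k\le\delta\le1}\operatorname{err}(\eps,\delta)\to0\qquad(\eps\to0).
\]
Choose $k_\eps\to\infty$ so slowly that this remains true for $k=k_\eps$, and put
$\delta_\eps^*=1/k_\eps$. The assertion follows from the continuity of
$(U_\delta,R_\delta)$ at $\delta=0$.
\end{proof}

\section{Appendix}

Two auxiliary results were used above. The first is the existence of weak
solutions. The approximation is that of Soner \cite{So}. We include the argument
because Definition~\ref{weak} is formulated differently from his notion of
solution.

\begin{lemma}\label{exist}
Let $\eps,\delta,T>0$ and
$\int\psi_0(\eps y)\,(u_0^2\,dy+d|\nabla\chi_0|)<\infty$. Then \eqref{stefan} has
a weak solution on $(0,T)$.
\end{lemma}

\begin{proof}
Let $W(\phi)=18\phi^2(1-\phi)^2$ and $\chi^\eta=3\phi^2-2\phi^3$. For $\eta>0$,
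consider
\[
\delta\eta\,\partial_t\phi=\eta\Delta\phi-\eta^{-1}W'(\phi)+6\phi(1-\phi)u,\qquad
\eps^2\partial_tu+\partial_t\chi^\eta=\Delta u .
\]
By truncation and the construction of Modica \cite{Mo}, we can choose smooth,
compactly supported data with $0\le\phi(0)\le1$ and the following properties. As
$\eta\to0$, $u(0)\to u_0$ in the weighted $L_2$-space and $\chi^\eta(0)\to\chi_0$
in $L_{1,\loc}$. Moreover, $\frac\eta2|\nabla\phi(0)|^2+\eta^{-1}W(\phi(0))$
converges to $|\nabla\chi_0|$, with bounded weighted mass.

The solution is smooth and global. Indeed, $0\le\phi\le1$ by the maximum
principle, and the energy identity bounds $\int\chi^\eta$. The function
$w=\eps^2u+\chi^\eta$ solves $\eps^2\partial_tw-\Delta w=-\Delta\chi^\eta$. So
maximal regularity bounds $u$ in $L_p$ for all $p<\infty$, and the usual
bootstrap applies.

Let $\omega_t$ be Lebesgue measure, lifted by
\[
n=-\sqrt\eta\,\nabla\phi,\qquad b=\sqrt{2W(\phi)/\eta},\qquad v=\sqrt\eta\,\partial_t\phi .
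\]
Then \eqref{w1} and \eqref{w2} hold with $\chi^\eta$ in place of $\chi$.
Multiplying the first equation by $-X\cdot\nabla\phi$ gives \eqref{w3}.
Multiplying the two equations by $\zeta\partial_t\phi$ and $\zeta u$,
respectively, gives \eqref{w4} as an equality, with $\mu_0$ in place of
$|\nabla\chi_0|$.

With the weight $\psi_0(\eps y)$, Gronwall's lemma yields the bounds required in
Definition~\ref{weak}, uniformly in $\eta$. As in Section~2, a subsequence of
$\chi^\eta$ converges in $C([0,T];L_{1,\loc})$, $u$ converges strongly in
$L_2(0,T;L_{2,\loc})$, and $\omega_t$ converges in the sense of
Remark~\ref{moments}(b). The limit of $\chi^\eta$ is an indicator function,
because $W(\phi)\to0$ in $L_{1,\loc}$. The relations \eqref{w1}--\eqref{w4} pass
to the limit.
\end{proof}

The second result concerns the limit system and is uniform down to $\delta=0$.
The use of the time integral of the mean field is inspired by the work of
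Niethammer and Pego \cite{NP}.

\begin{lemma}\label{stab}
Let $\delta_1,\delta_2\in[0,A]$.

\noindent{\rm(i)} For $j=1,2$, let $R_j$ solve \eqref{ode} with coefficient
$\delta_j$, with $|m_j|\le A$ and $R_j(0)\le A$. Put $M_j(t)=\int_0^tm_j$. Then,
with $C=C(A,T)$,
\[
|R_1^3-R_2^3|(t)\le C\Big(|R_1(0)-R_2(0)|+|\delta_1-\delta_2|
+\sup_{[0,t]}|M_1-M_2|\Big).
\]

\noindent{\rm(ii)} Let $(U_j,R_j)$ solve \eqref{lsw} with coefficient $\delta_j$,
with the same data, and with bounded $U_j$. Then
$|U_j|\le\|U_0\|_\infty+8\pi N_*T$, and
\[
\sup|R_1^3-R_2^3|+\sup\Big|\int_0^t(U_1-U_2)\,d\tau\Big|\le C|\delta_1-\delta_2| .
\]
\end{lemma}

\begin{proof}
(i) Let $r_\delta(Z)$ be the inverse function of $Z=R^3/3+\delta R^2/2$ for
$Z\ge0$, extended by zero to $Z<0$. Then $R_j=r_{\delta_j}(Z_j)$, where
\[
\dot Z_j=m_jR_j-2\qquad\text{on all of }[0,T].
\]
The function $r_\delta$ is concave on $[0,\infty)$ and bounded there by
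$(3Z)^{1/3}$. This implies
\[
|r_\delta(Z)-r_\delta(Z')|\le3^{1/3}|Z|^{-2/3}|Z-Z'|\qquad(Z\ne0).
\]
Furthermore, $|\partial_\delta r_\delta|\le\frac12$, and $r_\delta^3$ is
$3$-Lipschitz in $Z$.

Growth of $R_1$ requires $R_1>2/A$, so $\dot R_1\le A^2/2$. Hence $R_1$ has
bounded variation, and integration by parts gives
\[
\Big|\int_0^t(m_1-m_2)R_1\Big|\le C\sup_{[0,t]}|M_1-M_2| .
\]
We have $\dot Z_1\le-1$ whenever $Z_1\le1/(3A^3)$, so that
$\int_0^T|Z_1|^{-2/3}\,dt\le C$. The estimate now follows from Gronwall's lemma,
applied to
\[
(Z_1-Z_2)(t)=(Z_1-Z_2)(0)+\int_0^t(m_1-m_2)R_1+\int_0^tm_2(R_1-R_2).
\]

(ii) The second equation in \eqref{lsw} can be written as
\begin{equation}\label{linear}
\partial_tU-\Delta U+U\int_{R>0}\frac{4\pi R^2}{R+\delta}\,\N_0(x,dR_0)
=\int_{R>0}\frac{8\pi R}{R+\delta}\,\N_0(x,dR_0).
\end{equation}
The coefficient of $U$ is bounded and nonnegative, and the right side lies in
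$[0,8\pi N_*]$. The bound on $U_j$ is thus a consequence of the maximum principle.
The function $M=\int_0^t(U_1-U_2)\,d\tau$ is bounded and solves
\[
\partial_tM-\Delta M=-\frac{4\pi}3\int(R_1^3-R_2^3)\,\N_0(x,dR_0),\qquad M(0)=0.
\]
By Duhamel's formula and part (i),
\[
\|M(t)\|_\infty\le C\int_0^t\Big(|\delta_1-\delta_2|
+\sup_{\tau'\le\tau}\|M(\tau')\|_\infty\Big)d\tau .
\]
Gronwall's lemma and part (i) complete the proof.
\end{proof}

\end{document}
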